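\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Stationary SQG with arbitrary forcing]{The sharp H\"older range for non-unique stationary solutions of SQG with arbitrary forcing}
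\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stationary surface quasi-geostrophic (SQG) equation with dissipation $\nu\Lambda^\gamma$ on the torus. Let $\frac12<\alpha<1$ and $0<\gamma\le 2-\alpha$. We prove that every force $f=\Delta G$ with $G\in C^{2\alpha-1}$, including $f=0$, admits infinitely many weak solutions with $\Lambda^{-1}\theta\in C^\alpha$. The condition on the force is necessary. The range of exponents is sharp, endpoints included: for $\nu>0$ and $f=0$, the only solution is zero if $\alpha\ge1$ or $\gamma>2-\alpha$. The solutions are obtained by convex integration with periodic arrays of traveling vortices, which remove the transport error.

\bigskip

CLASSIFICATION CODE: 35Q35, 35Q86, 76B47, 76D03.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec-int}

The forced surface quasi-geostrophic equation (SQG)
\begin{equation}\label{sqg}
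\partial_t\theta+u\cdot\nabla\theta+\nu\Lambda^\gamma\theta=f,\qquad u=\nabla^\perp\Lambda^{-1}\theta,
\end{equation}
is a model for the temperature on the boundary of a rotating stratified fluid, see \cite{CMT}. Here $\Lambda=(-\Delta)^{\frac12}$, $\nabla^\perp=(-\partial_2,\partial_1)$, $\nu\ge0$ and $\gamma>0$. We work on $\T^2=\R^2/2\pi\Z^2$, with $\theta$ and $f$ real and of mean zero. For all $s\in\R$ we write $C^s$ for $B^s_{\infty,\infty}$. This is the usual H\"older space if $s>0$ is not an integer, while $C^1$ is the Zygmund class, which contains the Lipschitz functions.

Global weak solutions of the unforced equation were obtained by Resnick \cite{Res} and Marchand \cite{Mar}. Buckmaster, Shkoller and Vicol \cite{BSV} adapted the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLS1} to prove non-uniqueness with $\Lambda^{-1}\theta\in C_tC_x^\alpha$, $\alpha<\frac45$. A second proof is due to Isett and Ma \cite{IM1}. Dai, Giri and Radu \cite{DGR} and Isett and Looi \cite{IL} then reached all $\alpha<1$. This is the Onsager threshold, since the Hamiltonian is conserved when $\theta\in L^3_{t,x}$ \cite{IV}. Non-uniqueness with suitably chosen time dependent forces was shown in \cite{BHP,DP2,CFMS,MS}, and flexibility in Lebesgue spaces in \cite{BJN}.

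These constructions make essential use of the time variable, and less is known about stationary solutions. For $f=0$, Cheng, Kwon and Li \cite{CKL} found nontrivial stationary solutions with $\Lambda^{-1}\theta\in C^\alpha$ when $\frac12\le\alpha<\frac23$ and $\gamma<2-\alpha$. Dai and Peng \cite{DP} treated $\frac12\le\alpha<\frac34$ and $\gamma<2-\alpha$. They obtained two solutions for \emph{some} force $f=\Delta G$ with $G\in C^{2\alpha-1}$, which is produced by the iteration and cannot be prescribed. Gismondi and Radu \cite{GR} constructed intermittent stationary solutions, in a paraproduct sense, below the regularity $\theta\in\dot H^{-\frac12}$. To our knowledge, $\frac23$ has remained the best H\"older exponent for a prescribed force.

In this paper we reach every $\alpha<1$, for every force that this regularity permits, and we show that the resulting range cannot be enlarged.

\subsection{Equivalent form of the stationary equation}
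\label{sec-form}

Let $\eta=\Lambda^{-1}\theta$ be the stream function and put $\{g,h\}=\nabla^\perp g\cdot\nabla h$. The stationary equation reads
\begin{equation}\label{stat}
N(\eta)+\nu\Lambda^{1+\gamma}\eta=f,\qquad N(\eta)=\{\eta,\Lambda\eta\}.
\end{equation}
The term $N(\eta)$ is the double divergence of a trace-free symmetric tensor, a structure studied in \cite{IM2}. We represent such tensors by complex numbers. Identify $k\in\R^2$ with $k_1+ik_2$, so that $k^2$ is a complex square, and let $D=\partial_1+i\partial_2$ and $\bar D=\partial_1-i\partial_2$. For complex valued $R$ and real $g$ of mean zero, set
\[
\cD R=\tfrac12\im(\bar D^2R),\qquad \cD^{-1}g=2iD^2\Delta^{-2}g .
\]
Then $\cD\cD^{-1}g=g$. Define the symmetric bilinear operator
\begin{equation}\label{T}
T(g,h)=\int_0^\infty (De^{-t\Lambda}g)(De^{-t\Lambda}h)\,dt .
\end{equation}
Lemma \ref{le-stress} below shows that
\begin{equation}\label{NT}
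N(\eta)=\cD T(\eta,\eta)
\end{equation}
for smooth $\eta$, and that $T$ is bounded from $\dot H^{\frac12}\times\dot H^{\frac12}$ to $L^1$. We use \eqref{NT} to define $N(\eta)$ for $\eta\in\dot H^{\frac12}$.

\subsection{Notion of weak solutions and main results}
\label{sec-result}

For smooth $\varphi$, the commutator
\[
[\nabla^\perp\Lambda^{-1},\nabla\varphi]\theta=\nabla^\perp\Lambda^{-1}\cdot(\theta\nabla\varphi)-\nabla\varphi\cdot\nabla^\perp\Lambda^{-1}\theta
\]
is bounded from $\dot H^{-\frac12}$ to $\dot H^{\frac12}$, see \cite{CKL}. We use the same notion of solution as \cite{CKL,DP}.

\begin{Definition}\label{def}
We call $\theta\in\dot H^{-\frac12}(\T^2)$ a stationary weak solution of \eqref{sqg} if
\[
\tfrac12\big\langle\theta,[\nabla^\perp\Lambda^{-1},\nabla\varphi]\theta\big\rangle+\nu\langle\theta,\Lambda^\gamma\varphi\rangle=\langle f,\varphi\rangle
\qquad\text{for all }\varphi\in C^\infty(\T^2).
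\]
\end{Definition}

The first term equals $\langle N(\eta),\varphi\rangle$ for smooth $\theta$, and hence for all $\theta\in\dot H^{-\frac12}$ by continuity. Thus the definition says that \eqref{stat} holds in the sense of distributions. Our main result is the following.

\begin{Theorem}\label{thm}
Let $\nu\ge0$, $\frac12<\alpha<1$ and $0<\gamma\le2-\alpha$. For every $G\in C^{2\alpha-1}(\T^2)$, equation \eqref{sqg} with $f=\Delta G$ has infinitely many stationary weak solutions $\theta$ with $\Lambda^{-1}\theta\in C^\alpha(\T^2)$. Their stream functions are dense, in the uniform norm, in the space of continuous functions of mean zero.

Conversely, if \eqref{sqg} has a stationary weak solution with $\Lambda^{-1}\theta\in C^\alpha(\T^2)$, then $f=\Delta G$ for some $G\in C^{2\alpha-1}(\T^2)$.
\end{Theorem}

This contains the non-uniqueness theorems of \cite{CKL} and \cite{DP}. Their case $\alpha=\frac12$ follows by taking a slightly larger exponent. Outside the range of Theorem \ref{thm}, the Hamiltonian balance holds.

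\begin{Theorem}\label{thm-rigid}
Let $\nu\ge0$, $\gamma>0$, $\alpha>\frac12$ and $f\in C^\infty(\T^2)$. Assume that $\alpha\ge1$, or that $\nu>0$ and $\gamma>2-\alpha$. Then every stationary weak solution with $\eta=\Lambda^{-1}\theta\in C^\alpha(\T^2)$ satisfies
\begin{equation}\label{balance}
\nu\|\Lambda^{\frac{1+\gamma}2}\eta\|_{L^2}^2=\int_{\T^2}f\eta\,dx,
\end{equation}
where the left side is read as $0$ if $\nu=0$.
\end{Theorem}

Identity \eqref{balance} confines $\eta$ to a ball of $L^2$ if $\nu>0$, and to a hyperplane if $\nu=0$ and $f\ne0$. In both cases the density statement of Theorem \ref{thm} fails. For $f=0$, the two theorems give a complete answer.

\begin{Corollary}\label{cor}
Let $\nu>0$, $\gamma>0$ and $\alpha>\frac12$. The unforced equation has a nonzero stationary weak solution $\theta\in B^{\alpha-1}_{\infty,\infty}(\T^2)$ if and only if $\alpha<1$ and $\gamma\le2-\alpha$.
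\end{Corollary}

The delicate case of Theorem \ref{thm-rigid} is the critical one, $\theta\in B^0_{\infty,\infty}$. Such a $\theta$ need not be a function, and the commutator argument of Constantin, E and Titi \cite{CET} only shows that the flux is bounded. We use stationarity to show that it vanishes.

It matters in these statements that the force is prescribed. If one may choose the force, then the classical argument of Meshalkin and Sinai \cite{MeS} and Yudovich \cite{Yud} for Kolmogorov flows carries over to SQG, and it gives two solutions with no restriction on the exponents.

\begin{Proposition}\label{prop-smooth}
For all $\nu\ge0$ and $\gamma>0$ there is a real analytic force for which \eqref{sqg} has two distinct real analytic stationary solutions.
\end{Proposition}

Section \ref{sec-outline} explains the scheme. Theorem \ref{thm} is proved in Section \ref{sec-proof}. Theorem \ref{thm-rigid} and Proposition \ref{prop-smooth} are proved in Section \ref{sec-rigid}.

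\section{A convex integration scheme without transport error}
\label{sec-outline}

This section is only motivation. Throughout the paper, $\|\cdot\|$ is the supremum norm.

Suppose that $\eta_n$ solves \eqref{stat} up to an error $\cD R_n$. We add a perturbation $w$ of frequency $\lambda$ and amplitude $a\sim\lambda^{-\alpha}$, where $\lambda$ is $K$ times the previous frequency. The stress $T(w,w)$ has size $a^2\lambda\sim\lambda^{1-2\alpha}$, and its slow part is to cancel $R_n$. For the iteration to continue, the new error must be smaller than the old one by the factor $K^{1-2\alpha}$.

When $w$ is a sum of modulated plane waves, the largest error comes from the transport term $\nabla^\perp\eta_n\cdot\nabla\Lambda w$. Its relative size is $\|\nabla\eta_n\|/(a\lambda)\sim K^{\alpha-1}$, and this gives the restriction $\alpha<\frac23$ of \cite{CKL}. In \cite{DP} each of two solutions is perturbed only at every second step. The relative size becomes $K^{2(\alpha-1)}$, which gives $\alpha<\frac34$. The other errors from the nonlinearity have relative size at most $K^{-1}$ and would allow every $\alpha<1$.

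We remove the transport error by including the drift in the equation for the building block. We find smooth periodic solutions $\Psi(y;S,c)$ of
\[
(\nabla^\perp\Psi+c^\perp)\cdot\nabla\Lambda\Psi=0,
\]
in which the drift $c^\perp$ and the mean stress $S_0+S$ can be prescribed independently. The constant $S_0$ is harmless, since $\cD S_0=0$. Up to a frequency truncation, the perturbation is
\[
w(x)=a\,\Psi\Big(\lambda x;-\frac{R_n(x)}{a^2\lambda},\frac{\nabla\eta_n(x)}{a\lambda}\Big).
\]
The block is a periodic array of three small vortices with total strength zero. Their positions are chosen so that the array travels against the drift at exactly the speed needed to stay at rest. Their two free strengths control the two components of the stress. The resulting estimates have no logarithmic loss, so $K$ can be kept fixed. This is why we reach the endpoints $\gamma=2-\alpha$ and $G\in C^{2\alpha-1}$.

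The idea that a profile solving such a cell problem should lead to the Onsager exponent is due to De Lellis and Sz\'ekelyhidi \cite{DLS2}, in the setting of the Euler equations. The Mikado flows of \cite{DS} are a family of stationary solutions parametrized by their stress, without drift. Traveling vortices were used as building blocks in the time dependent intermittent schemes of Bru\`e, Colombo and Kumar \cite{BCK} and Bru\`e, Jin and Nguyen \cite{BJN}. Point vortices of generalized SQG equations were desingularized by Lyapunov--Schmidt reduction in \cite{ADPMW,CQZZ}. We follow that strategy, but give a full proof, since we need smooth profiles, smooth dependence on parameters and control of the stress.

\section{Proof of the main theorem}
\label{sec-proof}

\subsection{Nonlocal operators and auxiliary lemmas}
\label{sec-prep}

We begin with the stress operator.

\begin{Lemma}\label{le-stress}
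Identity \eqref{NT} holds for smooth $\eta$ of mean zero. Moreover
\[
\|T(g,h)\|_{L^1}\lesssim\|g\|_{\dot H^{\frac12}}\|h\|_{\dot H^{\frac12}},\qquad
\|T(\eta,\eta)\|_{C^{2\alpha-1}}\lesssim\|\eta\|_{C^\alpha}^2\quad\text{for }\tfrac12<\alpha<1 .
\]
\end{Lemma}

\begin{proof}
Let $\Phi=e^{-t\Lambda}\eta$, so that $\partial_t\Phi=-\Lambda\Phi$ and $\partial_t^2\Phi=-\Delta\Phi$. Then
\[
N(\eta)=\int_0^\infty\partial_t\{\Phi,\partial_t\Phi\}\,dt=-\int_0^\infty\{\Phi,\Delta\Phi\}\,dt .
\]
This gives \eqref{NT}, because
\[
-\{\Phi,\Delta\Phi\}=(\partial_1^2-\partial_2^2)(\partial_1\Phi\,\partial_2\Phi)-\partial_1\partial_2\big((\partial_1\Phi)^2-(\partial_2\Phi)^2\big)=\cD\big[(D\Phi)^2\big].
\]
The $L^1$ bound follows from the Cauchy--Schwarz inequality and Plancherel's theorem. If $\|\eta\|_{C^\alpha}\le1$, then $\|\nabla\Phi\|\lesssim t^{\alpha-1}$ and $\|\nabla^2\Phi\|\lesssim t^{\alpha-2}$, and both decay exponentially as $t\to\infty$. Hence $T(\eta,\eta)$ is bounded, and its increments over a distance $r$ are at most a constant times
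\[
\int_0^rt^{2\alpha-2}\,dt+r\int_r^\infty t^{2\alpha-3}\,dt\lesssim r^{2\alpha-1}. \qedhere
\]
\end{proof}

Next we study one vortex in the plane in a weak external field. Let $B=\{|x|\le2\}$. Functions on $B$ are extended by zero, and
\[
Ig(x)=\frac1{2\pi}\int\frac{g(x')}{|x-x'|}\,dx'
\]
is the operator $\Lambda^{-1}$ on $\R^2$. It is compact on the space $C(B)$ of continuous functions. For a unit vector $e$, put $x^e=x-2(x\cdot e)e$ and $\mathbb H_e=\{x\cdot e>0\}$. If $g(x^e)=-g(x)$, then for $x\in\mathbb H_e$
\begin{equation}\label{reflect}
Ig(x)=\int_{\mathbb H_e}I_e(x,x')g(x')\,dx',\qquad
I_e(x,x')=\frac1{2\pi}\Big(\frac1{|x-x'|}-\frac1{|x^e-x'|}\Big).
\end{equation}
The kernel $I_e$ is symmetric and strictly positive on $\mathbb H_e\times\mathbb H_e$.

Let $\Theta_0$ be the function of integral one that is a multiple of $e^{-1/(1-|x|^2)}$ for $|x|<1$ and vanishes elsewhere. The function $W=I\Theta_0$ is smooth and radial. Applying \eqref{reflect} to $-\partial_e\Theta_0$ gives $-\partial_eW>0$ on $\mathbb H_e$. Also
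\[
\Delta W(0)=-\Lambda\Theta_0(0)=-\frac1{2\pi}\int\frac{\Theta_0(0)-\Theta_0(x)}{|x|^3}\,dx<0 .
\]
So $W$ is a smooth function of $|x|^2\in[0,\infty)$ with strictly negative derivative. Let $W_1$ be its value on the unit circle. It follows that $\Theta_0=H_0(W)$ for some $H_0\in C^\infty(\R)$ which vanishes on $(-\infty,W_1]$. The function $V=H_0'(W)$ satisfies $V\nabla W=\nabla\Theta_0$. It is positive for $0<|x|<1$ and zero for $|x|\ge1$.

\begin{Lemma}\label{le-vortex}
There are a neighborhood $\mathcal O$ of $0$ in $C(B)$, a finite dimensional space $\mathcal H\subset C_c^\infty((W_1,\infty))$ and a smooth map
\[
\mathcal O\ni P\mapsto(\Theta[P],b[P],H[P])\in C(B)\times\R^2\times\mathcal H,
\]
with value $(\Theta_0,0,0)$ at $P=0$, such that
\begin{equation}\label{vortex}
\Theta=(H_0+H)(I\Theta+P+b\cdot x)\ \text{ on }B,\qquad\int\Theta\,dx=1,
\end{equation}
and $\supp\Theta\subset\{|x|\le\frac32\}$. If $P$ is a smooth function of $x\in B$ and of finitely many parameters, then so is $\Theta$, and
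\begin{equation}\label{b}
b=-\int\Theta\,\nabla P\,dx .
\end{equation}
\end{Lemma}

\begin{proof}
The linearization of \eqref{vortex} in $(\Theta,b,H)$ at $(\Theta_0,0,0)$ and $P=0$ is
\[
\mathcal A(\phi,b,H)=\Big(\phi-V(I\phi+b\cdot x)-H(W),\ \int\phi\,dx\Big)\in C(B)\times\R .
\]
We first let $H$ range over all of $C_c^\infty((W_1,\infty))$ and prove that $\mathcal A$ is onto. Since $\mathcal A(\cdot,0,0)$ is Fredholm, the range of $\mathcal A$ is closed. Suppose that it is annihilated by $(\mu,\sigma)$, where $\mu$ is a measure on $B$ and $\sigma\in\R$. Then
\begin{equation}\label{annih}
\mu=I(V\mu)-\sigma\ \text{ on }B,\qquad\int xV\,d\mu=0,\qquad\int H(W)\,d\mu=0\ \text{ for all }H .
\end{equation}
On $B$, the operator $I$ maps measures to $L^{3/2}$, $L^{3/2}$ to $L^3$, and $L^3$ to $C(B)$. So $\mu$ is a continuous function.

Fix $e$, and put $\mu_e(x)=\mu(x)-\mu(x^e)$ and $g=V\mu_e$. Then $\mu_e=Ig$ on $B$, and \eqref{reflect} gives
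\[
|g(x)|\le V(x)\int_{\mathbb H_e}I_e(x,x')|g(x')|\,dx',\qquad x\in\mathbb H_e .
\]
Multiply by $-\partial_eW>0$ and integrate over $\mathbb H_e$. The two sides have the same integral, because $I(V\partial_eW)=\partial_eW$. Hence the inequality is an equality, and $g$ does not change sign on $\mathbb H_e$. On the other hand,
\[
\int_{\mathbb H_e}(x\cdot e)\,g\,dx=\int(x\cdot e)V\mu\,dx=0 .
\]
Thus $g=0$ and $\mu_e=0$. As $e$ is arbitrary, $\mu$ is radial. The last condition in \eqref{annih} now shows that $\mu=0$ in the unit disc. Then $V\mu=0$, and the first condition gives $\mu=-\sigma$ on $B$. Therefore $\sigma=0$ and $\mu=0$, and $\mathcal A$ is onto.

The range of $\mathcal A(\cdot,0,0)$ has finite codimension, so $\mathcal A$ remains onto when $H$ is restricted to a suitable finite dimensional space $\mathcal H$. Its kernel is then finite dimensional. The implicit function theorem, applied on a closed complement of the kernel, gives the smooth map. If $\mathcal O$ is small, then $I\Theta+P+b\cdot x<W_1$ for $\frac32\le|x|\le2$, and $\Theta$ vanishes there.

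On functions supported in $\{|x|\le\frac32\}$, the operator $I$ is bounded from $C(B)$ to $C^{1/2}(B)$, and from $C^{j+1/2}(B)$ to $C^{j+3/2}(B)$ for all integers $j\ge0$. Composition with a smooth function is a smooth map on each of these spaces. If $P$ is smooth in $x$ and the parameters, induction in \eqref{vortex} shows that $\Theta$ depends smoothly on the parameters with values in every $C^{j+1/2}(B)$. Finally, by \eqref{vortex}, $\Theta\nabla(I\Theta+P+b\cdot x)$ is the gradient of a function with compact support in the interior of $B$. We integrate and use $\int\Theta\nabla I\Theta\,dx=0$ to obtain \eqref{b}.
\end{proof}

The last lemma of this subsection concerns point vortices on a slightly sheared torus. For $s\in\R$ let
\[
\cL=\{2\pi(m-sn,n):m,n\in\Z\},\qquad\cL^*=\{(m,n+sm):m,n\in\Z\}.
\]
The heat kernel of $\R^2/\cL$ is
\begin{equation}\label{heat}
\cK_t(y)=\frac1{4\pi^2}\sum_{k\in\cL^*}e^{-t|k|^2+ik\cdot y}=\frac1{4\pi t}\sum_{\ell\in\cL}e^{-|y-\ell|^2/4t}.
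\end{equation}
On functions of mean zero, the multipliers $|k|^{-1}$ and $k^2|k|^{-3}$ have the kernels
\begin{equation}\label{kernels}
\cG=\frac1{\sqrt\pi}\int_0^\infty\Big(\cK_t-\frac1{4\pi^2}\Big)t^{-\frac12}\,dt,\qquad
\Sigma=-\frac2{\sqrt\pi}\int_0^\infty D^2\cK_t\;t^{\frac12}\,dt .
\end{equation}
They are even, and smooth away from $\cL$. By separating the term $\ell=0$ in \eqref{heat}, we see that the regular parts
\[
\cG(y)-\frac1{2\pi|y|},\qquad\Sigma(y)+\frac{y^2}{2\pi|y|^3}
\]
are smooth and even near $0$. The regular part of $\Sigma$ at $y=0$ is still given by the integral in \eqref{kernels}, since $D^2$ of a radial function vanishes at the origin. For $1\le i,j\le3$, let $\cG_{ij}$ and $\Sigma_{ij}$ be the full kernels if $i\ne j$, and the regular parts if $i=j$.

Consider strengths $\Gamma=(\Gamma_1,\Gamma_2)$ and positions $z=(z_1,z_2)\in(\R^2)^2$. We always set $\Gamma_3=-\Gamma_1-\Gamma_2$ and $z_3=0$. Define
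\[
v_i^0(\Gamma,z)=\sum_{j=1}^3\Gamma_j\nabla\cG_{ij}(z_i-z_j),\qquad
\cS^0(\Gamma,z)=\sum_{i,j=1}^3\Gamma_i\Gamma_j\Sigma_{ij}(z_i-z_j).
\]
Let $z_1^*=(\pi,0)$ and $z_2^*=(-s\pi,\pi)$. For $i\neq j$ the point $z_i^*-z_j^*$ is a half period, where the gradient of an even periodic function vanishes. Hence
\begin{equation}\label{equil}
v_i^0(\Gamma,z^*)=0\qquad\text{for all }\Gamma .
\end{equation}

\begin{Lemma}\label{le-points}
There are a rational $s$ and strengths $\Gamma^*$ with $\Gamma_1^*\Gamma_2^*\Gamma_3^*\ne0$ such that the map $(\Gamma,z)\mapsto(v_1^0,v_2^0,\cS^0)\in\R^4\times\C$ has an invertible differential at $(\Gamma^*,z^*)$.
\end{Lemma}

\begin{proof}
By \eqref{equil} the differential is block triangular, with diagonal blocks $\partial_z(v_1^0,v_2^0)$ and $\partial_\Gamma\cS^0$. We show that both are invertible at $\Gamma=(1,0)$ for all small $s\ne0$. It then suffices to fix such a rational $s$ and take $\Gamma^*=(1,\Gamma_2^*)$ with $\Gamma_2^*\neq0$ small.

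Let $h_t$ be the heat kernel of $\R/2\pi\Z$. Jacobi's triple product formula reads
\[
2\pi h_t(x)=\sum_{n\in\Z}q^{n^2}e^{inx}=\prod_{n\ge1}(1-q^{2n})(1+2q^{2n-1}\cos x+q^{4n-2}),\qquad q=e^{-t}.
\]
So $h_t$ is a positive function of $\cos x$ with positive derivative, and
\begin{equation}\label{theta}
h_t(0)>h_t(\pi)>0,\qquad h_t''(0)<0<h_t''(\pi).
\end{equation}
The formula also shows that $h_t(\pi)/h_t(0)$ is strictly increasing in $t$.

\smallskip
\emph{The first block.} For $\Gamma=(1,0)$ we have $v_1^0=-\nabla\cG(z_1)$ and $v_2^0=\nabla\cG(z_2-z_1)-\nabla\cG(z_2)$. At $s=0$ we therefore need the matrices $\nabla^2\cG(\pi,0)$ and $\nabla^2\cG(\pi,\pi)-\nabla^2\cG(0,\pi)$ to be invertible. Since $\cK_t(y)=h_t(y_1)h_t(y_2)$ in this case, they are the integrals against $(\pi t)^{-1/2}dt$ of
\begin{gather*}
\diag\big(h_t''(\pi)h_t(0),\ h_t(\pi)h_t''(0)\big),\\
\diag\big((h_t''(\pi)-h_t''(0))h_t(\pi),\ (h_t(\pi)-h_t(0))h_t''(\pi)\big).
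\end{gather*}
By \eqref{theta}, each has a positive first entry and a negative second entry. So the first block is invertible at $s=0$, and by continuity for small $s$.

\smallskip
\emph{The second block.} For $k=(m,n+sm)$ we have
\[
\sum_j\Gamma_je^{ik\cdot z_j^*}=(-1)^m\Gamma_1+(-1)^n\Gamma_2+\Gamma_3 .
\]
This vanishes if $m$ and $n$ are even. It equals $-2\Gamma_1$, $-2\Gamma_2$, $2\Gamma_3$ on the classes $\mathcal P_1$, $\mathcal P_2$, $\mathcal P_3$ where $(m,n)$ is (odd, even), (even, odd), (odd, odd), respectively. Thus
\[
\cS^0(\Gamma,z^*)=2\pi^{-\frac52}\sum_{j=1}^3\Gamma_j^2Z_j(s),\qquad
Z_j(s)=\int_0^\infty t^{\frac12}\sum_{(m,n)\in\mathcal P_j}k^2e^{-t|k|^2}\,dt .
\]
Each inner sum is a linear combination of the values of $D^2\cK_t$ at $0$ and at the three half periods. By \eqref{heat}, it decays exponentially in $t+t^{-1}$, together with its derivatives in $s$. So we may differentiate under the integral.

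At $\Gamma=(1,0)$, the two partial derivatives of $\cS^0$ are $4\pi^{-5/2}(Z_1+Z_3)$ and $4\pi^{-5/2}Z_3$. We must show that $\im(\overline{Z_1}Z_3)\ne0$. The symmetry $k\mapsto ik$ gives $Z_3(0)=0$. It is therefore enough to prove that
\begin{equation}\label{Zsigns}
Z_1(0)>0\qquad\text{and}\qquad\im Z_3'(0)<0 .
\end{equation}

Let $\vartheta_e(t)$ and $\vartheta_o(t)$ be the sums of $e^{-tn^2}$ over the even and the odd integers. The quotient $(\vartheta_e-\vartheta_o)/(\vartheta_e+\vartheta_o)=h_t(\pi)/h_t(0)$ is strictly increasing, and hence so is $\vartheta_e/\vartheta_o$. Therefore
\[
Z_1(0)=\int_0^\infty t^{\frac12}\sum_{\mathcal P_1}(m^2-n^2)e^{-t(m^2+n^2)}\,dt
=\int_0^\infty t^{\frac12}(\vartheta_o\vartheta_e'-\vartheta_o'\vartheta_e)\,dt>0 .
\]
Next, with $y=n+sm$ we have $\im(k^2)e^{-t|k|^2}=-t^{-1}me^{-tm^2}\frac d{dy}e^{-ty^2}$. Hence
\[
\im Z_3'(0)=-\int_0^\infty t^{-\frac12}\Big(\sum_{m\text{ odd}}m^2e^{-tm^2}\Big)\frac{d^2}{dy^2}\Big|_{y=1}\sum_{l\in\Z}e^{-t(y+2l)^2}\,dt .
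\]
The sum over $l$ is a positive multiple of $h_{\pi^2/4t}(\pi y)$. Its second derivative at $y=1$ is positive by \eqref{theta}. This proves \eqref{Zsigns}.
\end{proof}

\subsection{Building blocks}
\label{sec-blocks}

We now replace the point vortices by the smooth vortices of Lemma \ref{le-vortex}.

\begin{Proposition}\label{prop-block}
There are $S_0\in\C$ and a smooth real function
\[
\Psi(y;S,c)=\sum_{k\in\Z^2\setminus\{0\}}\Psi_k(S,c)e^{ik\cdot y},
\]
defined for $y\in\T^2$ and for $(S,c)$ in a neighborhood of $\{|S|\le1,\ |c|\le1\}\subset\C\times\R^2$, such that
\begin{gather}
(\nabla_y^\perp\Psi+c^\perp)\cdot\nabla_y\Lambda_y\Psi=0,\label{cell}\\
\sum_{k\ne0}\frac{k^2}{2|k|}|\Psi_k(S,c)|^2=S_0+S .\label{cellstress}
\end{gather}
\end{Proposition}

\begin{proof}
Take $s$ and $\Gamma^*$ from Lemma \ref{le-points}. Let the parameters $(\rho,\Gamma,z,c)$ be close to $(0,\Gamma^*,z^*,0)$. The number $\rho$ will be the size of the vortices, but for now it may have either sign.

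\smallskip
\emph{Step 1: the shapes of the vortices.} Given $P_1,P_2,P_3\in\mathcal O$, let $\Theta_j=\Theta[P_j]$. For small $h\in\R^2$ put
\[
U_i(h)=c\cdot h+\sum_j\Gamma_j\int\cG_{ij}(z_i-z_j+h-\rho x')\Theta_j(x')\,dx' .
\]
All kernels here are smooth. Consider the system
\begin{equation}\label{fixed}
P_i(x)=\frac\rho{\Gamma_i}\big(U_i(\rho x)-U_i(0)\big)=\frac{\rho^2}{\Gamma_i}\int_0^1x\cdot\nabla U_i(\tau\rho x)\,d\tau,\qquad x\in B .
\end{equation}
Its right side is $\rho^2$ times a smooth $C(B)$ valued function of $(P_1,P_2,P_3)$ and the parameters. The implicit function theorem gives a solution which depends smoothly on the parameters. By \eqref{fixed}, $P_i$ is $\rho^2$ times a smooth function of $x$ and the parameters. By Lemma \ref{le-vortex}, $\Theta_i$ is smooth in $x$ and the parameters. By Taylor's formula, $\Theta_i-\Theta_0$ is $\rho^2$ times a smooth $C(B)$ valued function of the parameters.

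\smallskip
\emph{Step 2: the positions and strengths.} By \eqref{b} we have $b[P_i]=-\rho^2v_i/\Gamma_i$, where
\[
v_i=c+\sum_j\Gamma_j\iint\nabla\cG_{ij}\big(z_i-z_j+\rho(x-x')\big)\Theta_i(x)\Theta_j(x')\,dx\,dx' .
\]
The kernels $\nabla\cG_{ij}=\nabla\cG_{ji}$ are odd and $\sum_i\Gamma_i=0$. Hence
\begin{equation}\label{action}
\Gamma_1v_1+\Gamma_2v_2+\Gamma_3v_3=0 .
\end{equation}
Define also
\[
\cS=\frac1\rho\sum_i\Gamma_i^2\mathcal Q(\Theta_i)+\sum_{i,j}\Gamma_i\Gamma_j\iint\Sigma_{ij}\big(z_i-z_j+\rho(x-x')\big)\Theta_i(x)\Theta_j(x')\,dx\,dx',
\]
where
\[
\mathcal Q(\Theta)=-\frac1{2\pi}\iint\frac{(x-x')^2}{|x-x'|^3}\Theta(x)\Theta(x')\,dx\,dx' .
\]
The quadratic form $\mathcal Q$ is bounded on $C(B)$, and a rotation by $\pi/2$ shows that $\mathcal Q(\Theta_0)=0$. By Step 1, $\rho^{-1}\mathcal Q(\Theta_i)$ is $\rho$ times a smooth function. So $v_i$ and $\cS$ are smooth in all the parameters, also at $\rho=0$, where they equal $c+v_i^0$ and $\cS^0$.

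Let $\cS^*=\cS^0(\Gamma^*,z^*)$. By \eqref{equil}, Lemma \ref{le-points} and the implicit function theorem, the equations
\[
v_1=v_2=0,\qquad\cS=\cS^*+\sigma
\]
determine $(\Gamma,z)$ as a smooth function of $(\rho,\sigma,c)$ near $0$ in $\R\times\C\times\R^2$. By \eqref{action} we also have $v_3=0$. Thus $b[P_i]=0$ for $i=1,2,3$.

\smallskip
\emph{Step 3: the periodic solution.} Fix a small $\rho>0$ and put
\[
\Omega(y)=\sum_{\ell\in\cL}\sum_{i=1}^3\frac{\Gamma_i}{\rho^2}\,\Theta_i\Big(\frac{y-z_i-\ell}\rho\Big),\qquad\psi=\cG*\Omega,
\]
with convolution on $\R^2/\cL$. These functions are smooth in $(y,\sigma,c)$ and have mean zero, and $\Lambda\psi=\Omega$. For $y=z_i+\rho x$ with $x\in B$, \eqref{fixed} gives
\[
\psi(y)+c\cdot y=\frac{\Gamma_i}\rho I\Theta_i(x)+U_i(\rho x)+c\cdot z_i=\frac{\Gamma_i}\rho\big(I\Theta_i+P_i\big)(x)+\text{const}.
\]
By \eqref{vortex} with $b=0$, the function $\Omega$ is a smooth function of $\psi+c\cdot y$ on each of these discs. It vanishes outside the discs and their translates. Therefore $(\nabla^\perp\psi+c^\perp)\cdot\nabla\Omega=0$ everywhere. A change of variables and Parseval's identity give
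\[
\cS=\int_{\R^2/\cL}\Omega\,(\Sigma*\Omega)\,dy=4\pi^2\sum_{k\in\cL^*\setminus\{0\}}\frac{k^2}{|k|}|\psi_k|^2 ,
\]
where $\psi_k$ are the Fourier coefficients of $\psi$.

Let $n_0$ be the denominator of $s$, so that $n_0\cL^*\subset\Z^2$. For $A>0$ the function $\Psi(y)=A\psi(n_0y)$ is defined on $\T^2$. It solves \eqref{cell} with $c$ replaced by $An_0c$, and the sum in \eqref{cellstress} equals $A^2n_0(\cS^*+\sigma)/8\pi^2$. We take $A$ large and use $A^2n_0\sigma/8\pi^2$ and $An_0c$ as the new parameters.
\end{proof}

\subsection{Main iteration result}
\label{sec-iter}

Fix a radial $\chi\in C_c^\infty(\R^2)$ with $\chi=1$ for $|\xi|\le\frac12$ and $\chi=0$ for $|\xi|\ge1$. Let $P_{\le r}$ be the multiplier with symbol $\chi(\xi/r)$. We call $m(-i\nabla)$ a multiplier of degree $d\in\R$ if $m$ is smooth on $\R^2\setminus\{0\}$ and homogeneous of degree $d$.

\begin{Proposition}\label{prop-iter}
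Let $\lambda$ be a positive integer, $a>0$ and $0<\kappa\le1$. Let $\eta:\T^2\to\R$ and $R:\T^2\to\C$ be smooth, with $\eta$ of mean zero and
\begin{equation}\label{hyp}
\begin{aligned}
\|\nabla\eta\|&\le a\lambda,&\qquad\|\nabla^2\eta\|+\|\nabla\Lambda\eta\|&\le\kappa a\lambda^2,\\
\|R\|&\le a^2\lambda,&\|\nabla R\|&\le\kappa a^2\lambda^2 .
\end{aligned}
\end{equation}
Then there are a smooth real function $w$ of mean zero and a smooth $R'$ such that
\begin{gather}
N(\eta+w)-N(\eta)+\cD R=\cD R',\label{new-eq}\\
\|R'\|+\lambda^{-1}\|\nabla R'\|\le C\kappa a^2\lambda,\label{new-R}\\
\|m(-i\nabla)w\|\le C_ma\lambda^d\quad\text{for every multiplier of degree }d .\label{new-w}
\end{gather}
The constant $C$ is absolute, and $C_m$ depends only on $m$.
\end{Proposition}

\begin{proof}
Set
\[
p(x)=\Big(-\frac{R(x)}{a^2\lambda},\frac{\nabla\eta(x)}{a\lambda}\Big).
\]
By \eqref{hyp}, $p$ takes values in $\{|S|\le1,\ |c|\le1\}$ and $\|\nabla p\|\lesssim\kappa\lambda$. On this set, $\Psi_k$ and its first derivatives are bounded by numbers $\omega_k$ which decay faster than any power of $|k|$. Define
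\[
A_k=P_{\le\lambda/16}\big[\Psi_k(p)\big],\qquad w=a\sum_{k\ne0}A_k(x)e^{i\lambda k\cdot x}.
\]
Then
\begin{equation}\label{Ak}
\|A_k\|\lesssim\omega_k,\qquad\|A_k-\Psi_k(p)\|+\lambda^{-1}\|\nabla A_k\|\lesssim\kappa\omega_k .
\end{equation}
The function $w$ is smooth and real, and its frequencies have modulus at least $15\lambda/16$.

\smallskip
\emph{Freezing the coefficients.} Let $m$ have degree $d$. Let $L_k$ be the convolution kernel on $\R^2$ with symbol $m(k+\xi)\chi(4\xi)$. This symbol is supported in $|\xi|\le\frac14$ and each of its derivatives is $O(|k|^d)$. So $\int(1+|z|)|L_k|\,dz\lesssim|k|^d$, and $\int L_k\,dz=m(k)$. We have
\[
m(-i\nabla)\big(A_ke^{i\lambda k\cdot x}\big)=\lambda^de^{i\lambda k\cdot x}\int L_k(z)A_k(x-z/\lambda)\,dz .
\]
By \eqref{Ak}, the last integral is $m(k)\Psi_k(p(x))+O(\kappa|k|^d\omega_k)$. Summing in $k$ gives
\begin{equation}\label{freeze}
m(-i\nabla)w(x)=a\lambda^d\Big[\big(m(-i\nabla_y)\Psi\big)(\lambda x;p(x))+O(\kappa)\Big],
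\end{equation}
uniformly in $x$. In particular \eqref{new-w} holds.

Now consider
\[
E=N(\eta+w)-N(\eta)=(\nabla^\perp\eta+\nabla^\perp w)\cdot\nabla\Lambda w+\nabla^\perp w\cdot\nabla\Lambda\eta .
\]
By \eqref{freeze} and the choice of $p$, the first term is $a^2\lambda^3$ times the left side of \eqref{cell} at $(\lambda x;p(x))$, up to an error $O(\kappa a^2\lambda^3)$. The second term is $O(\kappa a^2\lambda^3)$ by \eqref{hyp} and \eqref{new-w}. Hence
\begin{equation}\label{E}
\|E\|\lesssim\kappa a^2\lambda^3 .
\end{equation}
Let $Q=P_{\le\lambda/2}$. By \eqref{NT}, $QE=\cD\big[QT(w,w)+2QT(\eta,w)\big]$. So \eqref{new-eq} holds with $R'=R_H+R_L+R_M$, where
\[
R_H=\cD^{-1}(1-Q)E,\qquad R_L=QT(w,w)+R-a^2\lambda S_0,\qquad R_M=2QT(\eta,w).
\]
We check that each of the three terms satisfies \eqref{new-R}.

\smallskip
\emph{The high frequency error.} Summing over dyadic shells, we see that $\cD^{-1}(1-Q)$ and $\nabla\cD^{-1}(1-Q)$ have norms $O(\lambda^{-2})$ and $O(\lambda^{-1})$ on $L^\infty$. The bound for $R_H$ follows from \eqref{E}.

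\smallskip
\emph{The low frequency error.} By \eqref{T},
\[
T(e^{i\xi\cdot x},e^{i\xi'\cdot x})=-\frac{\xi\xi'}{|\xi|+|\xi'|}\,e^{i(\xi+\xi')\cdot x},
\]
where $\xi\xi'$ is the complex product. In $T(w,w)$, the terms with indices $k+k'\ne0$ have frequencies at least $7\lambda/8$ and are removed by $Q$. The terms with $k+k'=0$ have frequencies at most $\lambda/8$ and are unchanged. Thus
\[
QT(w,w)=a^2\lambda\sum_{k\neq0}\iint\widetilde L_k(z,z')A_k(x-z/\lambda)A_{-k}(x-z'/\lambda)\,dz\,dz',
\]
where $\widetilde L_k$ is the kernel on $\R^4$ with symbol
\[
\frac{(k+\xi)(k-\xi')}{|k+\xi|+|k-\xi'|}\,\chi(4\xi)\chi(4\xi').
\]
Its integral is $k^2/(2|k|)$, and $\iint(1+|z|+|z'|)|\widetilde L_k|\lesssim|k|$. From \eqref{Ak} and \eqref{cellstress} we obtain
\[
QT(w,w)=a^2\lambda S_0-R+O(\kappa a^2\lambda),\qquad\|\nabla QT(w,w)\|\lesssim\kappa a^2\lambda^2 .
\]
Together with the hypothesis on $\nabla R$, this gives the bound for $R_L$.

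\smallskip
\emph{The mixed error.} Let $\eta^\sharp=\eta-P_{\le\lambda/4}\eta$. The frequencies of $T(P_{\le\lambda/4}\eta,w)$ exceed $\lambda/2$, so $R_M=2QT(\eta^\sharp,w)$. We have
\[
\|\nabla e^{-t\Lambda}\eta^\sharp\|\le\|\nabla\eta^\sharp\|\lesssim\lambda^{-1}\|\nabla^2\eta\|\le\kappa a\lambda .
\]
The operators $e^{-t\Lambda}$ and $(t\Lambda)^2e^{-t\Lambda}$ are uniformly bounded on $L^\infty$. So \eqref{new-w}, applied to $\nabla$ and $\nabla\Lambda^{-2}$, gives $\|\nabla e^{-t\Lambda}w\|\lesssim a\lambda(1+t\lambda)^{-2}$. Integrating in $t$, we find $\|R_M\|\lesssim\kappa a^2\lambda$. Bernstein's inequality gives the bound for $\nabla R_M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}

Put $\beta=2\alpha-1\in(0,1)$ and $F=\cD^{-1}\Delta G$. Multipliers of degree zero are bounded on $C^\beta$, so $F\in C^\beta$, and $\cD F=f$. Let $\eta_0$ be any smooth function of mean zero. We construct solutions arbitrarily close to $\eta_0$.

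We will choose an integer $K\ge2$, then $M\ge1$, and last an integer $\lambda_0\ge1$. Set
\[
\lambda_n=\lambda_0K^n,\qquad\delta_n=MK^{-n\beta},\qquad a_n=(\delta_n/\lambda_n)^{\frac12}=M^{\frac12}\lambda_0^{-\frac12}K^{-n\alpha}.
\]
We construct smooth pairs $(\eta_n,R_n)$ satisfying
\begin{gather}
N(\eta_n)+\nu\Lambda^{1+\gamma}\eta_n=\cD(P_{\le\lambda_n}F+R_n),\label{ind1}\\
\|\nabla\eta_n\|+\lambda_n^{-1}\big(\|\nabla^2\eta_n\|+\|\nabla\Lambda\eta_n\|\big)\le a_{n+1}\lambda_{n+1},\label{ind2}\\
\|R_n\|+\lambda_n^{-1}\|\nabla R_n\|\le\delta_{n+1}.\label{ind3}
\end{gather}
For $n=0$ take $R_0=T(\eta_0,\eta_0)+\nu\cD^{-1}\Lambda^{1+\gamma}\eta_0-P_{\le\lambda_0}F$. The left sides of \eqref{ind2} and \eqref{ind3} are bounded independently of $\lambda_0$. So both inequalities hold for all $\lambda_0\ge1$, provided $M$ is large in terms of $K$ and the data.

Given $(\eta_n,R_n)$, apply Proposition \ref{prop-iter} with $\lambda=\lambda_{n+1}$, $a=a_{n+1}$ and $\kappa=K^{-1}$. Its hypotheses follow from \eqref{ind2} and \eqref{ind3}. Call the perturbation $w_{n+1}$, and set $\eta_{n+1}=\eta_n+w_{n+1}$ and
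\[
R_{n+1}=R'+\nu\cD^{-1}\Lambda^{1+\gamma}w_{n+1}-(P_{\le\lambda_{n+1}}-P_{\le\lambda_n})F .
\]
Then \eqref{ind1} holds at step $n+1$. In what follows, $C$ depends only on $\alpha$ and $\gamma$. By \eqref{new-w}, the left side of \eqref{ind2} at step $n+1$ is at most
\begin{equation}\label{close1}
Ca_{n+1}\lambda_{n+1}=CK^{\alpha-1}a_{n+2}\lambda_{n+2}.
\end{equation}
The assumption $\gamma\le2-\alpha$ gives $\gamma<\frac32$ and $\gamma-1-\alpha\le-\beta$. Hence
\[
a_{n+1}\lambda_{n+1}^{\gamma-1}=M^{\frac12}\lambda_0^{\gamma-\frac32}K^{(n+1)(\gamma-1-\alpha)}\le M^{-\frac12}\delta_{n+1}.
\]
By \eqref{new-R}, \eqref{new-w} and Bernstein's inequality, the left side of \eqref{ind3} at step $n+1$ is therefore at most
\begin{equation}\label{close2}
\begin{split}
&C\big(K^{-1}\delta_{n+1}+\nu a_{n+1}\lambda_{n+1}^{\gamma-1}+\lambda_n^{-\beta}\|F\|_{C^\beta}\big)\\
&\qquad\le C\big(K^{\beta-1}+\nu K^\beta M^{-\frac12}+K^{2\beta}M^{-1}\|F\|_{C^\beta}\big)\delta_{n+2}.
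\end{split}
\end{equation}
Choose $K$ so that $CK^{\alpha-1}\le1$ and $CK^{\beta-1}\le\frac12$. Then choose $M$ so large that the last two terms in \eqref{close2} contribute at most $\frac12\delta_{n+2}$. By \eqref{close1} and \eqref{close2}, the induction closes for every $\lambda_0$.

Let $\eta=\eta_0+\sum_{n\ge1}w_n$. The sequence $\lambda_n$ is geometric and $a_n$ is a constant multiple of $\lambda_n^{-\alpha}$. By \eqref{new-w},
\[
\sum_{n\ge1}|w_n(x+h)-w_n(x)|\lesssim\sum_{n\ge1}a_n\min\{1,\lambda_n|h|\}\le C(K,M,\lambda_0,\alpha)|h|^\alpha .
\]
So $\eta\in C^\alpha$. The series converges in $C^s$ for every $s<\alpha$, and hence in $\dot H^{\frac12}$. By Lemma \ref{le-stress} and \eqref{ind3} we can pass to the limit in \eqref{ind1}. Thus $\theta=\Lambda\eta$ is a stationary weak solution. Finally,
\[
\|\eta-\eta_0\|\lesssim M^{\frac12}\lambda_0^{-\frac12},
\]
which is as small as we wish for large $\lambda_0$. This proves density, and in particular there are infinitely many solutions.

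Conversely, let $\eta\in C^\alpha$ solve \eqref{stat}. Then $N(\eta)\in C^{2\alpha-3}$ by Lemma \ref{le-stress}, and $\Lambda^{1+\gamma}\eta\in C^{\alpha-1-\gamma}\subset C^{2\alpha-3}$. Both have mean zero, so $G=\Delta^{-1}f\in C^{2\alpha-1}$. \qed

\section{Sharpness of the range}
\label{sec-rigid}

\subsection{The flux in the Zygmund class}

In this subsection $\eta\in C^1=B^1_{\infty,\infty}$ has mean zero, and implicit constants may depend on $\eta$. We regard $\Phi(x,t)=e^{-t\Lambda}\eta(x)$ as a function on $\R^2\times(0,\infty)$. The gradient $\nabla$ is taken in $x$, and $\partial$ stands for any of $\partial_1,\partial_2,\partial_t$.

Summing over dyadic blocks shows that every derivative of $\Phi$ of order $n\ge2$ is $O(t^{1-n})$. Let $d$ be the hyperbolic distance, given by the metric $t^{-2}(dx^2+dt^2)$. For $X=(x,t)$ and $X'=(x',t')$ we then have
\begin{equation}\label{Lip}
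|\nabla\Phi(X)-\nabla\Phi(X')|\lesssim d(X,X')\le\Big|\log\frac{t'}t\Big|+2\log\Big(1+\frac{|x-x'|}t\Big).
\end{equation}
The velocity $\nabla^\perp\Phi$ may be as large as $\log(1/t)$. The next lemma says that wherever it is large, a stationary solution is close to a shear flow at scale $t$.

\begin{Lemma}\label{le-sweep}
If $\eta\in C^1$ and $N(\eta)\in C^{-1}$, then $|\nabla^\perp\Phi\cdot\nabla\partial\Phi|\lesssim t^{-1}$.
\end{Lemma}

\begin{proof}
Fix $X_0=(x_0,r)$, and let $\zeta_0=D\Phi(X_0)$ and $v=\nabla^\perp\Phi(X_0)$. We have $2\cD[\zeta_0D\Phi]=-v\cdot\nabla\Delta\Phi$. So \eqref{NT} gives, in the sense of distributions,
\[
v\cdot\nabla\Lambda\eta=N(\eta)-\int_0^\infty\cD\big[(D\Phi(\cdot,t)-\zeta_0)^2\big]\,dt .
\]
Apply one of the operators $\partial_1e^{-r\Lambda}$, $\partial_2e^{-r\Lambda}$, $\Lambda e^{-r\Lambda}$, and evaluate at $x_0$. The derivatives of order $j$ of its kernel are $O(r^{-3-j}(1+|x|/r)^{-3})$.

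The term $N(\eta)$ contributes $O(r^{-2})$, since it lies in $C^{-1}$. For $t\le r$ we move $\cD$ onto the kernel. By \eqref{Lip}, this part contributes at most a constant times
\[
r^{-3}\int_0^r\big(1+\log(r/t)\big)^2\,dt\lesssim r^{-2}.
\]
For $t\ge r$ we use $|\cD[(D\Phi-\zeta_0)^2](X)|\lesssim t^{-2}(1+d(X_0,X))$. This part contributes at most a constant times
\[
r^{-1}\int_r^\infty t^{-2}\big(1+\log(t/r)\big)\,dt\lesssim r^{-2}.
\]
As $X_0$ is arbitrary, we have shown that $|\nabla^\perp\Phi\cdot\nabla\partial\partial_t\Phi|\lesssim t^{-2}$ everywhere. With \eqref{Lip} this gives
\[
|v\cdot\nabla\partial\partial_t\Phi(x_0,t)|\lesssim t^{-2}\big(1+\log(t/r)\big),\qquad t\ge r .
\]
Integration over $t\in(r,\infty)$ yields $|v\cdot\nabla\partial\Phi(X_0)|\lesssim r^{-1}$.
\end{proof}

For $0<\eps\le1$ write $g_\eps=e^{\eps^2\Delta}g$, and define the flux
\[
\Pi_\eps=\int_{\T^2}N(\eta)_\eps\,\eta_\eps\,dx .
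\]

\begin{Lemma}\label{le-flux}
Suppose that $\eta\in C^s$ for some $s>1$, or that $\eta\in C^1$ and $N(\eta)\in C^{-1}$. Then $\liminf_{\eps\to0}|\Pi_\eps|=0$.
\end{Lemma}

\begin{proof}
\emph{Step 1: a local formula.} We argue as in \cite{CET}. Since $\int N(\eta_\eps)\eta_\eps\,dx=0$,
\[
\Pi_\eps=\int_{\T^2}\pi_\eps\,dx,\qquad\pi_\eps=\tfrac12\im\Big[\big(T(\eta,\eta)_\eps-T(\eta_\eps,\eta_\eps)\big)\bar D^2\eta_\eps\Big].
\]
Let $\mathfrak g$ be the Gaussian probability measure whose density is the kernel of $e^\Delta$. For fixed $x$ put
\[
Y=(x+\eps h,t),\qquad Y'=(x+\eps h',t),\qquad\zeta=\nabla\Phi(Y)-\nabla\Phi(Y').
\]
Then $((D\Phi)^2)_\eps-(D\Phi_\eps)^2=\frac12\iint\zeta^2\,d\mathfrak g(h)\,d\mathfrak g(h')$ at $(x,t)$. For a constant vector $\zeta$ we have $\frac12\im(\zeta^2\bar D^2)=-(\zeta\cdot\nabla)(\zeta^\perp\cdot\nabla)$. Therefore
\begin{equation}\label{pi}
\pi_\eps(x)=-\frac12\int_0^\infty\!\!\iint\zeta^\perp\cdot\nabla^2\eta_\eps(x)\,\zeta\;d\mathfrak g(h)\,d\mathfrak g(h')\,dt .
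\end{equation}
By \eqref{Lip}, $|\zeta|\lesssim d(Y,Y')\le2\log(1+\eps|h-h'|/t)$. With $X=(x,\eps)$, the substitution $t=\eps\tau$ and \eqref{Lip} show that
\begin{equation}\label{integral}
\int_0^\infty\!\!\iint d(Y,Y')^2\big(1+d(X,Y)+d(X,Y')\big)\,d\mathfrak g(h)\,d\mathfrak g(h')\,dt\lesssim\eps .
\end{equation}
In particular,
\begin{equation}\label{pi1}
|\pi_\eps(x)|\lesssim\eps|\nabla^2\eta_\eps(x)|\lesssim1 .
\end{equation}
If $\eta\in C^s$ with $s>1$, then $\eps\|\nabla^2\eta_\eps\|\to0$ and we are done. From now on we assume $N(\eta)\in C^{-1}$.

\smallskip
\emph{Step 2: the flux is small where the velocity is large.} Let $J$ be the kernel with symbol
\[
e^{|\xi|-|\xi|^2}=2e^{-|\xi|^2}\cosh|\xi|-e^{-|\xi|^2}e^{-|\xi|}.
\]
It is a Schwartz function minus the convolution of a Gaussian with the Poisson kernel. So $|J(h)|\lesssim(1+|h|)^{-3}$ and $\int J\,dh=1$. Moreover
\begin{equation}\label{J}
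\eta_\eps(x)=\int J(h)\Phi(x-\eps h,\eps)\,dh .
\end{equation}
Let $v=\nabla^\perp\eta_\eps(x)$. By \eqref{J} and \eqref{Lip}, $|v-\nabla^\perp\Phi(X)|\lesssim1$. Lemma \ref{le-sweep} and \eqref{Lip} then give
\begin{equation}\label{vPhi}
t'\,|v\cdot\nabla\partial\Phi(X')|\lesssim1+d(X,X')\qquad\text{for all }X'=(x',t').
\end{equation}
Inserting this in \eqref{J}, we get $|\nabla^2\eta_\eps(x)v|\lesssim\eps^{-1}$. Integrating \eqref{vPhi} along the geodesic from $Y$ to $Y'$, we get
\[
|v\cdot\zeta|\lesssim d(Y,Y')\big(1+d(X,Y)+d(X,Y')\big).
\]
For a symmetric matrix $A$, expansion of $\zeta^\perp$ along $v$ and $v^\perp$ gives
\[
|v|\,|\zeta^\perp\cdot A\zeta|\le|\zeta|^2|Av|+|A|\,|\zeta|\,|v\cdot\zeta| .
\]
We use this in \eqref{pi} with $A=\nabla^2\eta_\eps(x)$. By \eqref{integral},
\begin{equation}\label{pi2}
|\nabla\eta_\eps(x)|\,|\pi_\eps(x)|\lesssim1 .
\end{equation}

\smallskip
\emph{Step 3: averaging over scales.} Let $U=\nabla\eta_\eps$ and $\langle U\rangle=(1+|U|^2)^{1/2}$. By \eqref{pi1} and \eqref{pi2},
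\[
|\pi_\eps|^5\lesssim\eps^2|\nabla U|^2\langle U\rangle^{-3}.
\]
The Hessian of $U\mapsto\langle U\rangle$ is at least $\langle U\rangle^{-3}$ times the identity, and $\partial_\eps U=2\eps\Delta U$. Hence
\[
-\frac d{d\eps}\int_{\T^2}\langle U\rangle\,dx\ge2\eps\int_{\T^2}|\nabla U|^2\langle U\rangle^{-3}\,dx\gtrsim\eps^{-1}|\Pi_\eps|^5 .
\]
The dyadic blocks of $\nabla\eta$ are uniformly bounded and almost orthogonal in $L^2$. So $\|U\|_{L^2}^2\lesssim1+\log(1/\eps)$, and
\[
\int_{\eps_0}^1|\Pi_\eps|^5\,\frac{d\eps}\eps\lesssim\big(1+\log(1/\eps_0)\big)^{\frac12}.
\]
If $\liminf|\Pi_\eps|$ were positive, the left side would grow at least like $\log(1/\eps_0)$ as $\eps_0\to0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm-rigid}}

We first check that Lemma \ref{le-flux} applies. If $\nu=0$ or $\gamma\le1$, the hypotheses force $\alpha\ge1$. Then $\eta\in C^1$ and $N(\eta)=f-\nu\Lambda^{1+\gamma}\eta\in C^{-1}$.

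If $\nu>0$ and $\gamma>1$, then $\eta\in C^s$ for some $s$ with $\max\{\frac12,2-\gamma\}<s<1$. Whenever this holds, Lemma \ref{le-stress} and \eqref{stat} give $\Lambda^{1+\gamma}\eta\in C^{2s-3}$, that is, $\eta\in C^{2s-2+\gamma}$. The map $s\mapsto2s-2+\gamma$ doubles the distance to $2-\gamma$. By iteration, $\eta\in C^s$ for all $s<1$. One more step gives $\eta\in C^s$ for all $s<\gamma$, and so for some $s>1$.

Now test \eqref{stat} with $e^{2\eps^2\Delta}\eta$. This gives
\[
\Pi_\eps+\nu\|\Lambda^{\frac{1+\gamma}2}\eta_\eps\|_{L^2}^2=\int_{\T^2}f_\eps\eta_\eps\,dx .
\]
Let $\eps\to0$ along a sequence with $\Pi_\eps\to0$. By monotone convergence on the Fourier side, we obtain \eqref{balance}. \qed

\subsection{Proof of Proposition \ref{prop-smooth}}

If $\nu=0$, take $\theta=\pm\cos x_1$ and $f=0$. Let $\nu>0$. The stream functions $A\cos2x_2\pm\mu$ produce the same force in \eqref{stat} exactly when
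\begin{equation}\label{kolm}
2A\sin(2x_2)\,\partial_1(\Lambda-2)\mu+\nu\Lambda^{1+\gamma}\mu=0 .
\end{equation}
We seek $\mu$ in the form $(\Lambda-2)\mu=\sum_{j\in\Z}d_je^{ik_j\cdot x}$ with $k_j=(1,2j)$. Then \eqref{kolm} becomes
\begin{equation}\label{rec}
d_{j+1}-d_{j-1}=\sigma c_jd_j,\qquad\sigma=\frac\nu A,\qquad c_j=\frac{|k_j|^{1+\gamma}}{|k_j|-2}.
\end{equation}
Here $c_0=-1$, $c_j=c_{-j}>1$ for $j\ge1$, and $c_j\to\infty$. For $\sigma>0$ and $j\ge1$, the continued fractions
\[
r_j=\cfrac1{\sigma c_j+\cfrac1{\sigma c_{j+1}+\cdots}}
\]
converge locally uniformly in $\sigma$, and $r_j=1/(\sigma c_j+r_{j+1})$. Put $d_0=1$, and $d_j=-r_jd_{j-1}$ and $d_{-j}=(-1)^jd_j$ for $j\ge1$. Then \eqref{rec} holds for $j\ne0$. For $j=0$ it reads $2r_1=\sigma$. We have
\[
\frac{\sigma c_2}{1+\sigma^2c_1c_2}\le r_1\le\frac1{\sigma c_1}.
\]
So $2r_1-\sigma$ is positive for small $\sigma$ and negative for large $\sigma$, and it vanishes at some $\sigma>0$. Take $A=\nu/\sigma$. Since $r_j\to0$, the coefficients $d_j$ decay faster than exponentially. The real part of $\mu$ is then a nonzero real analytic solution of \eqref{kolm}. The two stream functions and their common force are real analytic. \qed

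\end{document}
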